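# Nonlinear expectations are g-expectations: representation and Doob–Meyer–Mertens decomposition without domination

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coquet, Hu, Mémin and Peng asked whether every sufficiently regular filtration-consistent nonlinear expectation is a $g$-expectation. They proved this for translation-invariant expectations under a domination condition. We show that continuity under bounded convergence suffices. The driver is then automatically continuous and of at most quadratic growth. The result extends to nonlinear evaluations with bounded interest rates. On an arbitrary filtration we construct the generator and prove the Doob–Meyer and Mertens decompositions, including the reflected one. No domination, convexity or independence of increments is assumed.

## 1. Introduction

### 1.1 The problem and earlier results

Dumitrescu, Elie, Sabbagh and Zhou [DESZ] proved a Mertens decomposition for the submartingales of the operator defined by a reflected BSDE with Lipschitz driver. This followed the decompositions of $g$-supermartingales in [P99, BPT, GIOOQ]. In all these works the operator is given by a BSDE from the start.

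The underlying question is whether this is a restriction at all. Coquet, Hu, Mémin and Peng [CHMP] asked whether $g$-expectations represent all "enough regular" filtration-consistent nonlinear expectations, and Peng stressed the question in his ICM lecture [P10]. They also asked whether the nonlinear Doob–Meyer decomposition holds beyond Brownian filtrations. To my knowledge, the best answers so far are the following.

- **Lipschitz domination.** Suppose $\mathcal E[\xi]-\mathcal E[\eta]\le \mathcal E^{g_\mu}[\xi-\eta]$. The representation was proved in [CHMP] for $g_\mu=\mu|z|$ and in [P05] for $g_\mu=\mu(|y|+|z|)$. Royer [R] and Cohen [C] treated more general filtrations. Zheng and Li [ZL] replaced $\mu|z|$ by a modulus of continuity.
- **Independent increments.** Hu, Ma, Peng and Yao [HMPY] and Zheng [Z24] obtained deterministic, locally Lipschitz drivers under further domination or regularity conditions.
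- **Convexity.** The penalty is represented in [DPR]. For deterministic convex drivers, [DHB] shows that well-posedness forces quadratic growth. Random convex drivers are obtained in [Z25] and [FLRZ] under assumed quadratic bounds.

### 1.2 Results

Let $(\Omega,(\mathcal F_t)_{t\le T},P)$ satisfy the usual conditions, with $\mathcal F_0$ trivial. Write $L^\infty_t=L^\infty(\mathcal F_t)$. An **evaluation** is a family of maps $\mathcal E_{s,t}:L^\infty_t\to L^\infty_s$ such that, for $r\le s\le t$:

- **(A1)** $\mathcal E_{t,t}\xi=\xi$ and $\mathcal E_{r,s}\mathcal E_{s,t}\xi=\mathcal E_{r,t}\xi$.
- **(A2)** $\mathcal E_{s,t}[1_\Gamma\xi]=1_\Gamma\mathcal E_{s,t}\xi$ for $\Gamma\in\mathcal F_s$.
- **(A3)** If $\xi\ge\eta$, then $\mathcal E_{s,t}\xi\ge\mathcal E_{s,t}\eta$. If moreover $\mathcal E_{0,t}\xi=\mathcal E_{0,t}\eta$, then $\xi=\eta$.
- **(A4)** If the $\xi_n$ are uniformly bounded and $\xi_n\to\xi$ a.s., then $\mathcal E_{0,t}\xi_n\to\mathcal E_{0,t}\xi$.
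- **(A5)** For a fixed $L\ge0$ and all constants $c\ge0$,
$$e^{-L(t-s)}c\le \mathcal E_{s,t}[\xi+c]-\mathcal E_{s,t}\xi\le e^{L(t-s)}c .$$

Axiom (A5) concerns only the addition of cash. For $L=0$ it is translation invariance. The translation-invariant $\mathcal F$-expectations of [CHMP] satisfy (A1)–(A3) and (A5) with $L=0$, so **(A4) is all that replaces domination**. The domination condition of [P05] implies (A3)–(A5).

**Theorem A.** *Let the filtration be generated by a $d$-dimensional Brownian motion $W$, and let $\mathcal E$ be an evaluation. There is a predictable driver $g(t,\omega,y,z)$, unique up to $dt\otimes dP$-null sets, with the following properties.*

1. *$g$ is continuous in $(y,z)$ and $L$-Lipschitz in $y$, and $g(t,0,0)=0$.*
2. *$g$ has at most quadratic growth:*
$$\int_0^T\sup_z\big(|g(t,0,z)|-K|z|^2\big)\,dt\longrightarrow0\quad\text{a.s. as }K\to\infty .$$
3. *For every $t$ and $\xi\in L^\infty_t$, the BSDE*
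$$Y_s=\xi+\int_s^t g(r,Y_r,Z_r)\,dr-\int_s^t Z_r\,dW_r,\qquad s\le t,$$
*has exactly one solution with $Y$ bounded and $\int_0^t|Z_r|^2dr<\infty$ a.s., and $Y_s=\mathcal E_{s,t}\xi$.*

Corollary 9 treats evaluations defined on $L^p$.

For a general filtration we use the following classes of processes.

- $\mathcal M$: local martingales, null at $0$, with jumps bounded by a constant.
- $\mathcal V$: predictable càdlàg processes of finite variation, null at $0$.
- $\mathcal B$: bounded predictable processes. A bounded adapted process $X$ with left limits is regarded as the element $X_-$ of $\mathcal B$.
- $\mathcal C$: adapted, càdlàg, increasing, purely discontinuous processes with $C_{0-}=0$ and $\Delta C_T=0$.

Write $(Y^n,M^n)\to(Y,M)$ if the $Y^n$ and $\Delta M^n$ are uniformly bounded and
$$r_n:=\langle M^n-M\rangle_T+\int_0^T|Y^n_t-Y_t|\,dt\to0\quad\text{in probability.}$$
A bounded adapted process $X$ is an *$\mathcal E$-supermartingale* if $\mathcal E_{s,t}X_t\le X_s$ for all $s\le t$. Submartingales and martingales are defined likewise.

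**Theorem B.** *For every evaluation on any filtration there is a map $G:\mathcal B\times\mathcal M\to\mathcal V$ such that:*

- **(G1)** *$G(1_DY,1_D\cdot M)=1_D\cdot G(Y,M)$ for predictable sets $D$.*
- **(G2)** *$|dG(Y,M)-dG(Y',M)|\le L|Y-Y'|\,dt$.*
- **(G3)** *If $(Y^n,M^n)\to(Y,M)$, then $G(Y^n,M^n)\to G(Y,M)$ in total variation, in probability.*
- **(G4)** *For $c,\varepsilon>0$ there is $K$ such that $|\Delta M|\le c$ implies $P\big(\int_0^T(|dG(0,M)|-K\,d\langle M\rangle)^+>\varepsilon\big)\le\varepsilon$.*

*A bounded càdlàg adapted process $X$ is an $\mathcal E$-supermartingale if and only if*
$$X=X_0+M-G(X,M)-A,\qquad M\in\mathcal M,\quad A\in\mathcal V\text{ increasing}.$$
*The pair $(M,A)$ is unique, and $A=0$ exactly when $X$ is an $\mathcal E$-martingale. For $\xi\in L^\infty_t$, the process $\mathcal E_{\cdot,t}\xi$ has a càdlàg version. This version is the unique bounded solution of $dY=dM-dG(Y,M)$, $Y_t=\xi$.*

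Section 7 extends $\mathcal E$ to stopping times. A *system* is a uniformly bounded family $X(\tau)\in L^\infty(\mathcal F_\tau)$, indexed by stopping times, with $X(\sigma)=X(\tau)$ on $\{\sigma=\tau\}$.

**Theorem C.** *A system satisfies $\mathcal E_{\sigma,\tau}X(\tau)\le X(\sigma)$ for all $\sigma\le\tau$ if and only if $X(\tau)=X_\tau$ for a process of the form*
$$X_t=X_0+M_t-G_t(X,M)-A_t-C_{t-},$$
*with $M\in\mathcal M$, $A\in\mathcal V$ increasing and $C\in\mathcal C$. The decomposition is unique.*

For a bounded càdlàg semimartingale $\ell$, define the reflected operator
$$\mathscr Y_{\sigma,\tau}\zeta=\operatorname*{ess\,sup}_{\sigma\le\theta\le\tau}\mathcal E_{\sigma,\theta}\big[\ell_\theta1_{\theta<\tau}+\zeta1_{\theta=\tau}\big].$$

**Theorem D.** *A system with $X(\tau)\ge\ell_\tau$ satisfies $X(\sigma)\le\mathscr Y_{\sigma,\tau}X(\tau)$ for all $\sigma\le\tau$ if and only if $X(\tau)=X_\tau$ for a process of the form*
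$$X_t=X_0+M_t-G_t(X,M)-A_t+A'_t+C_{t-},\qquad \int_0^T(X_{t-}-\ell_{t-})\,dA_t=0,$$
*with $M\in\mathcal M$, $C\in\mathcal C$, and $A,A'\in\mathcal V$ increasing and mutually singular. The decomposition is unique.*

For bounded processes, Theorem D extends the decomposition of [DESZ] to every evaluation and every filtration. The normalization $\mathcal E_{s,t}0=0$ contained in (A2) is harmless. If only $1_\Gamma\mathcal E_{s,t}\xi=1_\Gamma\mathcal E_{s,t}[1_\Gamma\xi]$ holds, apply the theorems to $\xi\mapsto\mathcal E_{s,t}[\xi+\mathcal E_{t,T}0]-\mathcal E_{s,T}0$.

### 1.3 None of (A3), (A4), (A5) can be dropped

Take $d=1$ and $\Gamma=\{W_T>0\}$, and let $\mathcal E_{T,T}$ be the identity. Each family below satisfies all the other axioms and has no BSDE representation.

- *Without strictness in (A3).* For $s<T$ let $\mathcal E_{s,t}\xi=E[\xi1_\Gamma|\mathcal F_s]/P(\Gamma|\mathcal F_s)$. Then $\mathcal E_{\cdot,T}1_{\Gamma^c}$ jumps at $T$.
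- *Without (A4).* For $s<T$ let $\mathcal E_{s,t}\xi=\frac12E[\xi+\xi^*|\mathcal F_s]$, where $\xi^*=\lim_{r\uparrow T}\operatorname{ess\,sup}(\xi|\mathcal F_r)$. Since $(1_\Gamma)^*=1$, the process $\mathcal E_{\cdot,T}1_\Gamma$ jumps at $T$.
- *Without (A5).* Let $\mathcal E_{s,t}\xi=E[\xi^3|\mathcal F_s]^{1/3}$. The cube root of $W$ stopped at $\pm1$ is an $\mathcal E$-martingale but not a semimartingale [Pr, Ch. IV].

These axioms are not necessary for a representation. In particular, our theorems do not cover operators that fail to be strictly monotone, or the vector-valued operators of [Z24].

### 1.4 Method and conventions

The domination method derives estimates from a dominating BSDE. We use no-arbitrage arguments instead. One cannot add or rescale $\mathcal E$-supermartingales, but one can switch between them on predictable sets. If a desired estimate failed, switching would produce supermartingales that converge to a riskless gain, contradicting (A3) and (A4). In the linear case, the passage from no-arbitrage to the semimartingale property is due to Delbaen and Schachermayer [DS]; see also [BSV].

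Let $\pi_n=\{iT2^{-n}:0\le i\le2^n\}$ and $\mathbb D=\bigcup_n\pi_n$. Let $[t]_n$ be the last point of $\pi_n$ not exceeding $t$. The notation $dB\le dB'$ means that $B'-B$ is increasing. The letter $\kappa$ denotes constants. "By symmetry" refers to the evaluation $\mathcal E^*_{s,t}\xi=-\mathcal E_{s,t}[-\xi]$.

We use these standard facts.

- **(S1)** A càdlàg adapted process $S$ is a semimartingale if the variables $(H\cdot S)_T$, for elementary predictable $|H|\le1$ on the grids $\pi_n$, are bounded in probability (Bichteler–Dellacherie; [DM, Ch. VIII], [BSV]).
- **(S2)** A semimartingale with $|\Delta S|\le c$ is uniquely $S_0+M+B$ with $M\in\mathcal M$ and $B\in\mathcal V$, and then $|\Delta B|\le c$ [JS, I.4.24]. We call $B$ the *drift*.
- **(S3)** Countably many $B^n\in\mathcal V$ can be written $dB^n=b^n\,d\Lambda$, with $b^n$ predictable and $\Lambda\in\mathcal V$ increasing [JS, I.3.13].
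- **(S4)** If $\langle M^n\rangle_T\to0$ in probability, then $\sup|M^n|\to0$ in probability. A family of increasing processes is bounded in probability if their compensators are (Lenglart's inequality, [JS, I.3.30]).

## 2. Path regularity

Let $\varphi_h(k)=\min(e^{Lh}k,e^{-Lh}k)$. This is the flow of $k'=-L|k|$.

**Lemma 1.**

(a) *If $\xi\ge\eta$ on $\Gamma\in\mathcal F_s$, then $\mathcal E_{s,t}\xi\ge\mathcal E_{s,t}\eta$ on $\Gamma$. The map $\mathcal E_{s,t}$ is $e^{LT}$-Lipschitz on $L^\infty$, and (A5) holds for $0\le c\in L^\infty_s$. For $k\in L^\infty_s$,*
$$\mathcal E_{s,t}[\xi+\varphi_{t-s}(k)]\le\mathcal E_{s,t}\xi+k,\tag{1}$$
$$|\mathcal E_{s,t}[\xi+k]-\mathcal E_{s,t}\xi-k|\le(e^{L(t-s)}-1)|k|.\tag{2}$$

(b) *$\mathcal E_{s,t}$ is continuous for bounded convergence, a.s. or in probability.*

(c) *Let $t_n\downarrow t$, and let $\xi_n\in L^\infty_{t_n}$ converge boundedly a.s. to $\xi\in L^\infty_t$. Then $\mathcal E_{t,t_n}\xi_n\to\xi$ a.s.*

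(d) *Let $\theta$ be a stopping time with finitely many values in $[0,T]\cup\{\infty\}$. Suppose $\mathcal E_{t,T}\xi\ge\mathcal E_{t,T}\eta$ on $\{\theta=t\}$ for each $t\le T$, and $\xi\ge\eta$ on $\{\theta=\infty\}$. Then $\mathcal E_{0,T}\xi\ge\mathcal E_{0,T}\eta$.*

(e) *Let $\xi_n$ be uniformly bounded with $\mathcal E_{0,T}\xi_n\le0$. If $(\xi_n-\delta1_\Gamma)^-\to0$ in probability for some $\delta>0$, then $P(\Gamma)=0$.*

*Proof.* (a) The first two claims follow from (A2), (A3) and (A5). They extend (A5) to simple $c$ and then to all $c\ge0$ in $L^\infty_s$. For (1) and (2), split according to the sign of $k$.

(b) If $\xi_n\downarrow\xi$, then $\mathcal E_{s,t}\xi_n\downarrow\eta\ge\mathcal E_{s,t}\xi$. By (A1) and (A4), $\mathcal E_{0,s}\eta=\mathcal E_{0,s}\mathcal E_{s,t}\xi$, so (A3) gives $\eta=\mathcal E_{s,t}\xi$. Increasing sequences are symmetric. In general, compare with $\sup_{m\ge n}\xi_m$ and $\inf_{m\ge n}\xi_m$, and use subsequences for convergence in probability.

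(c) Let $t<u\le T$. By (2) and (A1), $\mathcal E_{t,t_n}\xi_n$ is within $\kappa(u-t)$ of $\mathcal E_{t,u}\xi_n$ for large $n$. Also $\xi$ is within $\kappa(u-t)$ of $\mathcal E_{t,u}\xi$. Apply (b) and let $u\downarrow t$.

(d) Backward induction gives $\mathcal E_{t,T}\xi\ge\mathcal E_{t,T}\eta$ on $\{\theta\ge t\}$.

(e) We have $\xi_n\wedge\delta1_\Gamma\to\delta1_\Gamma$, so $\mathcal E_{0,T}[\delta1_\Gamma]\le0=\mathcal E_{0,T}0$. Apply (A3). ∎

**Proposition 2.** *Let $X$ be an $\mathcal E$-supermartingale, with no path regularity assumed. Set $X^+_t=\lim_{r\in\mathbb D,\,r\downarrow t}X_r$ for $t<T$ and $X^+_T=X_T$. Then $X^+$ is a well-defined càdlàg $\mathcal E$-supermartingale, and $X^+_t\le X_t$ a.s. for each $t$. If $X$ is an $\mathcal E$-martingale, then $X^+$ is a version of $X$.*

*Proof.* Fix $a<b$. Let $u_n$ be the number of upcrossings of $[a,b]$ along $\pi_n$, and let $\Gamma=\{u_n\uparrow\infty\}$. Given $m$, choose $n$ with $P(\Gamma\cap\{u_n<m\})\le1/m$.

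Let $\sigma_k\le\tau_k$ be the start and end of the $k$-th upcrossing along $\pi_n$, set equal to $T$ when they do not occur. The intervals $(\sigma_k,\tau_k]$ are disjoint, and so are the events $\{u_n=k-1\}$. Hence some $k\le m$ satisfies
$$E[\tau_k-\sigma_k]+P(u_n=k-1)\le(T+1)/m.$$
Write $\sigma=\sigma_k$ and $\tau=\tau_k$, and define on $\pi_n$
$$V_t=\begin{cases}0,&t\le\sigma,\\ X_t+\varphi_{t-\sigma}(-X_\sigma),&\sigma\le t\le\tau,\\ \varphi_{t-\tau}(V_\tau),&t\ge\tau.\end{cases}$$
By (1) and (A2), $V$ is an $\mathcal E$-supermartingale on the grid. Thus $\mathcal E_{0,T}V_T\le0$.

We have $|V_\tau-(X_\tau-X_\sigma)|\le\kappa(\tau-\sigma)$. Also $X_\tau-X_\sigma$ is at least $b-a$ on $\{u_n\ge k\}$ and vanishes on $\{u_n<k-1\}$. Therefore $(V_T-e^{-LT}(b-a)1_\Gamma)^-\to0$ in probability as $m\to\infty$. Lemma 1(e) gives $P(\Gamma)=0$. Taking all rational $a<b$, we see that one-sided limits along $\mathbb D$ exist and that $X^+$ is càdlàg and adapted.

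Let $s<t$, and take dyadic $s_n\downarrow s$ and $t_m\downarrow t$. By Lemma 1(c), $\mathcal E_{t,t_m}X_{t_m}\to X_t^+$. So $X^+_t\le X_t$, with equality for martingales. Next, $\mathcal E_{s_n,t}X_t^+=\lim_m\mathcal E_{s_n,t_m}X_{t_m}\le X_{s_n}$. Hence $\mathcal E_{s,t}X_t^+\le\mathcal E_{s,s_n}X_{s_n}\to X_s^+$. ∎

From now on, $\mathcal E$-martingales on any interval are taken càdlàg.

## 3. Switching

We need to express the inequality "$dS\le Z\,dW-g(t,Y,Z)\,dt$" before $g$ is known. When $L=0$, the definition below says simply that $S$ is locally an $\mathcal E$-supermartingale, and $Y$ plays no role.

A **pair** $(S,Y)$ consists of a càdlàg adapted process $S$ with bounded jumps and a process $Y\in\mathcal B$. Only the increments of $S$ matter, and we normalize $S_0=0$ when convenient. For $x\in L^\infty_s$, let $V=V^{s,x}$ be the pathwise solution of
$$V_t=x+S_t-S_s-L\int_s^t|V_r-Y_r|\,dr.\tag{3}$$
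For two pairs and the same $(s,x)$, put $e_r=(S_r-S_s)-(S'_r-S'_s)$. Gronwall's lemma gives
$$|V_t-V'_t|\le|e_t|+\kappa\int_s^t\big(|e_r|+|Y_r-Y'_r|\big)\,dr.\tag{4}$$
We also use the following elementary comparison, valid for increasing $C$:
$$k_s\ge0,\quad dk\ge dC-L|k|\,dt\quad\Longrightarrow\quad k_t\ge e^{-LT}(k_s+C_t-C_s)\ \text{ for }t\ge s.\tag{5}$$

For a predictable set $D\subset\Omega\times(0,T]$, write $D\cdot(S,Y)=(1_D\cdot S,1_DY)$. This makes sense if $D$ is elementary, if $D$ is a stochastic interval $(\sigma,\tau]$, or if $S$ is a semimartingale. A **patch** of finitely many pairs is $\sum_jD_j\cdot(S^j,Y^j)$, where the $D_j$ are disjoint predictable sets.

A pair with $S$ bounded is **super** if
$$\mathcal E_{s,t}V^{s,x}_t\le x\qquad\text{for all }s\le t,\ x\in L_s^\infty.$$
By (1), the pair $(0,0)$ is super. By (A1), it suffices to check the inequality within each interval of a partition. By (A2), patches of bounded super pairs along elementary sets are therefore super.

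By (4) and Lemma 1(b), the property passes to uniformly bounded limits in which $S^n_t\to S_t$ in probability for each $t$ and $Y^n\to Y$ in measure. Approximating a stopping time $\tau$ from above, we conclude that $(0,\tau]\cdot(S,Y)$ is super.

A general pair is called **super** if $(0,\tau]\cdot(S,Y)$ is super whenever the stopped process $S^\tau$ is bounded. By the limit property, it suffices to check this along any such stopping times $\tau_k$ with $P(\tau_k=T)\to1$. A pair is **sub** if $(-S,-Y)$ is super for $\mathcal E^*$. It is **fair** if it is both super and sub.

**Lemma 3.**

(a) *A bounded càdlàg adapted $X$ is an $\mathcal E$-supermartingale on $[s,t]$ if and only if $(s,t]\cdot(X,X)$ is super.*

(b) *If $(S,Y)$ is super and $(S',Y')$ is a pair with $dS'\le dS-L|Y-Y'|\,dt$, then $(S',Y')$ is super.*

(c) *Let $(S^n,Y^n)$ be super, with $\Delta S^n$ and $Y^n$ uniformly bounded. If $\sup|S^n-S|\to0$ in probability and $Y^n\to Y$ in measure, then $(S,Y)$ is super.*

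(d) *A patch of super pairs whose first components are semimartingales is super.*

(e) *Let $(S^n,0)$ be super, with $S^n$ uniformly bounded and $S^n_0=0$. Let $C^n$ be increasing processes, null at $0$, such that*
$$|S_T^n-C_T^n|+\int_0^T|S^n_t-C^n_t|\,dt\to0\quad\text{in probability}.$$
*If $P(\Gamma\cap\{C_T^n<\delta\})\to0$ for some $\delta>0$, then $P(\Gamma)=0$. In particular, if $(C,0)$ is super and $C$ is increasing, then $C$ is constant.*

*Proof.* (a) For the pair $(X,X)$, the solution of (3) is $V^{r,x}_u=X_u+\varphi_{u-r}(x-X_r)$. Use (1) in one direction, and take $x=X_r$ in the other.

(b) After stopping, both pairs are bounded. Then $d(V-V')\ge-L|V-V'|\,dt$, so $V\ge V'$ by (5).

(c) Let $S^\tau$ be bounded, and put $\sigma_n=\tau\wedge\inf\{t:|S^n_t-S_t|\ge1\}$. Then $P(\sigma_n=\tau)\to1$. The pairs $(0,\sigma_n]\cdot(S^n,Y^n)$ are uniformly bounded and converge to $(0,\tau]\cdot(S,Y)$.

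(d) Consider the sets $D$ for which $D\cdot(S,Y)+D^c\cdot(S',Y')$ is super. They include the elementary sets. They form a monotone class, by (c) and dominated convergence for stochastic integrals. Hence they include all predictable sets. Conclude by induction.

(e) Let $V^n$ solve (3) for $(S^n,0)$ with $s=0$ and $x=0$. By (4) and (5), $(V^n_T-e^{-LT}C_T^n)^-\to0$ in probability. Apply Lemma 1(e). For the last claim, stop $C$ when it has increased by $\delta$. ∎

## 4. The semimartingale property and quadratic growth

**Proposition 4.** *If $(S,Y)$ is super, then $S$ is a semimartingale.*

*Proof.* By Lemma 3(b) and stopping, we may assume that $Y=0$, $S_0=0$ and $|S|\le c$ for an integer $c$. On $\pi_n=\{t_i\}$ put
$$\Delta_i=S_{t_{i+1}}-S_{t_i},\qquad a_i=E[\Delta_i|\mathcal F_{t_i}],\qquad s_i=\sum_{j\le i}a_j^+,\qquad v_n=\sum_ia_i^+.$$
Let $\rho_{n,K}$ be the first $t_i$ with $s_i>K$, or $T$ if there is none. For every grid stopping time $\rho\le\rho_{n,K}$,
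$$E\sum_{t_i<\rho}|a_i|=2E\sum_{t_i<\rho}a_i^+-ES_\rho\le2K+c.\tag{6}$$
Expanding $S_\rho^2$ then gives $E\sum_{t_i<\rho}\Delta_i^2\le c^2+2c(2K+c)$. Consequently, for elementary $|H|\le1$ on $\pi_n$,
$$E\big[1_{v_n\le K}|(H\cdot S)_T|\big]\le\kappa_K.$$

Pass to a subsequence along which $1_{v_n\le K}\to R_K$ weakly in $L^2$ for every integer $K$. Then $R_K$ increases with $K$, and $E[R_K|(H\cdot S)_T|]\le\kappa_K$ for all dyadic elementary $|H|\le1$. Let $\Gamma=\{R_K=0\text{ for all }K\}$. If $P(\Gamma)=0$, these integrals are bounded in probability and (S1) applies. It remains to prove that $P(\Gamma)=0$. Note that $P(\Gamma\cap\{v_n\le K\})\to0$ for each $K$.

*The variance is small compared with the drift.* Fix $\varepsilon\in(0,1)$. Let $\tau_0=0$ and $\tau_{k+1}=\inf\{t>\tau_k:|S_t-S_{\tau_k}|>\varepsilon\}$, with $\inf\emptyset=\infty$. Put $J=S_{\tau_k}$ on $[\tau_k,\tau_{k+1})$ and $U=S-J$, so that $|U|\le\varepsilon$. Choose $N$ with $P(\tau_N\le T)\le\varepsilon$, and set
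$$\rho=\rho_{n,K}\wedge\min\{t_i:t_i\ge\tau_N\}.$$
At most $N$ of the grid increments $\Delta_iJ$ with $t_i<\rho$ are nonzero, and each is at most $2c$ in absolute value. Moreover,
$$\sum_{t_i<\rho}(\Delta_iU)^2=U_\rho^2-2\sum_{t_i<\rho}U_{t_i}\Delta_i+2\sum_{t_i<\rho}U_{t_i}\Delta_iJ.$$
Using (6) and $\Delta_i^2\le2(\Delta_iU)^2+2(\Delta_iJ)^2$, we obtain
$$E\sum_{t_i<\rho}\Delta_i^2\le8\varepsilon K+\kappa_N,\tag{7}$$
where $\kappa_N$ does not depend on $K$ or $n$.

*Extracting an almost riskless gain.* Put $w=2c+1$. Choose an integer $m\ge\kappa_N/\varepsilon$ and take $K=mw$. Then choose $n\ge1/\varepsilon$ with $P(\Gamma\cap\{v_n\le K\})\le\varepsilon$. The $m$ strategies
$$H_i^l=1\{t_i<\rho,\ a_i>0,\ (l-1)w<s_i\le lw\},\qquad 1\le l\le m,$$
have disjoint supports. By (7), one of them, called $H$, satisfies $E\sum_i H_i\Delta_i^2\le(8w+1)\varepsilon$. Set
$$C_t=\sum_{t_{i+1}\le t}H_ia_i,\qquad Q_t=\sum_{t_{i+1}\le t}H_i(\Delta_i-a_i).$$
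The process $C$ is increasing. Since $|a_i|\le2c$, we have $C_T\le w+2c$ always, and $C_T\ge1$ on $\{v_n>K,\ \tau_N>T\}$. Doob's inequality gives $E\sup Q^2\le\kappa\varepsilon$.

Switch $H$ off once $|Q|>1$. This changes $H$ with probability at most $\kappa\varepsilon$, and makes $H\cdot S$ bounded uniformly in $\varepsilon$. Since $H$ is elementary and $\{0,1\}$-valued, $(H\cdot S,0)$ is super. Finally,
$$|(H\cdot S)_t-C_t|\le|Q_t|+|S_t-S_{[t]_n}|,\qquad P(\Gamma\cap\{C_T<1\})\le\kappa\varepsilon.$$
Let $\varepsilon\to0$. Lemma 3(e) gives $P(\Gamma)=0$. ∎

We may now write every super or sub pair as $(M+B,Y)$, as in (S2), and patch along arbitrary predictable sets.

Given finitely many such pairs, write $dB^n=b^n\,d\Lambda$. Their **maximal patch** uses, at each $(t,\omega)$, the first index that maximizes $b^n$. Its drift is $\int\max_nb^n\,d\Lambda$. For every $M\in\mathcal M$, its martingale part $\widetilde M$ satisfies
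$$\langle\widetilde M-M\rangle\le\sum_n\langle M^n-M\rangle.\tag{8}$$

**Lemma 5.**

(a) *If $(M+B,Y)$ is super and $|\Delta M|\le c$, then $\Delta B\le c$.*

(b) *For $c,\varepsilon>0$ there is $K$ such that every super pair $(M+B,Y)$ with $|\Delta(M+B)|\le c$ satisfies*
$$P\Big(\int_0^T\big(dB-K\,d\langle M\rangle-L|Y|\,dt\big)^+>\varepsilon\Big)\le\varepsilon.$$

*Proof.* (a) The predictable set $D=\{\Delta B>c\}$ has finite sections. The pair $(1_D\cdot(M+B),0)$ is super. Its first component is increasing, with a strictly positive jump at each point of $D$. By Lemma 3(e), $D$ is evanescent.

(b) By Lemma 3(b) we may take $Y=0$. If the claim fails, there are super pairs $(M^n+B^n,0)$, with jumps bounded by $c$, that violate it for $K=2^n$. Restrict the $n$-th pair to the predictable set where the density of $dB^n-2^nd\langle M^n\rangle$ is positive. Then stop it when its drift reaches $\varepsilon$. After these changes, $B^n$ is increasing and
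$$2^n\langle M^n\rangle_T\le B_T^n\le\varepsilon+c,\qquad P(B_T^n\ge\varepsilon)>\varepsilon.$$
The event $\Gamma=\limsup_n\{B^n_T\ge\varepsilon\}$ has probability at least $\varepsilon$.

Let $(\widetilde M^m+C^m,0)$ be the maximal patch of the pairs $m\le n\le m'$. The drift $C^m$ is increasing and dominates each of these $B^n$. So we can choose $m'$ with $P(\Gamma\cap\{C_T^m<\varepsilon\})\le1/m$. By (8), $\langle\widetilde M^m\rangle_T\le(\varepsilon+c)2^{1-m}$.

Stop when $C^m\ge\varepsilon$ or $|\widetilde M^m|\ge1$. The stopped pairs are uniformly bounded, and Lemma 3(e) gives $P(\Gamma)=0$. This is a contradiction. ∎

Two consequences will be used repeatedly.

- A fair pair with $|\Delta M|\le c$ has $|\Delta B|\le c$.
- Consider a family of super pairs whose jumps and second components are uniformly bounded. If the brackets $\langle M\rangle_T$ are bounded in probability, so are the positive variations of the drifts.

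## 5. Construction of the generator

Call $(Y,M)\in\mathcal B\times\mathcal M$ **solvable** if $(M+B,Y)$ is a fair pair for some $B\in\mathcal V$.

**Lemma 6.** *Let $(M^n+B^n,Y^n)$ be fair, with $(Y^n,M^n)\to(Y,M)$ and $\sum_nr_n<\infty$ a.s. Write $dB^n=b^n\,d\Lambda$. Then $\int_0^T\sup_n|b^n|\,d\Lambda<\infty$ a.s., and both pairs*
$$\Big(M+\int\limsup_nb^n\,d\Lambda,\ Y\Big),\qquad\Big(M+\int\liminf_nb^n\,d\Lambda,\ Y\Big)$$
*are fair. In particular, every limit of solvable elements is solvable.*

*Proof.* The maximal patch $(M^{m,m'}+B^{m,m'},Y^{m,m'})$ of the pairs $m\le n\le m'$ is fair. By (8),
$$\langle M^{m,m'}-M\rangle_T+\int_0^T|Y^{m,m'}_t-Y_t|\,dt\le\sum_{n\ge m}r_n.$$
By Lemma 5, the positive variations of $B^{1,m'}$ are bounded in probability. Monotone convergence gives $\int(\sup_nb^n)^+d\Lambda<\infty$. By symmetry, $\int(\inf_nb^n)^-d\Lambda<\infty$.

By dominated convergence we can choose $m'=m'(m)$ so that $B^{m,m'}\to\int\limsup_n b^n\,d\Lambda$ in variation, in probability. Now apply (S4) and Lemma 3(c), for $\mathcal E$ and for $\mathcal E^*$. The lower limit is symmetric. The last assertion follows by passing to a subsequence with $\sum r_n<\infty$ a.s. ∎

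**Proposition 7.** *Every $(Y,M)\in\mathcal B\times\mathcal M$ is solvable.*

*Proof.* By patching and Lemma 6, it suffices to treat a constant $Y=y$.

**Step 1: a uniform estimate.** Let $M$ be bounded and quasi-left-continuous. For $h=T2^{-n}$ put
$$w_h(t)=\sup_{t\le r\le(t+h)\wedge T}|M_r-M_t|,\qquad \Psi^h_t=\mathcal E_{t,T}[e^{LT}w_h(t)].$$
We claim that $\sup_{t\in\mathbb D}\Psi_t^h\downarrow0$ a.s. as $h\downarrow0$.

Fix $\varepsilon>0$ and let $\sigma_h=\inf\{t\in\mathbb D:\Psi_t^h>\varepsilon\}$, possibly infinite. The stopping times $\theta_k=\min\{t\in\pi_k:\Psi^h_t>\varepsilon\}$ decrease to $\sigma_h$. Lemma 1(d) gives
$$\mathcal E_{0,T}\big[e^{LT}w_h(\theta_k)1_{\theta_k<\infty}\big]\ge\mathcal E_{0,T}\big[\varepsilon e^{-LT}1_{\theta_k<\infty}\big].$$
By right-continuity, $\limsup_kw_h(\theta_k)\le w_{2h}(\sigma_h)$ on $\{\sigma_h<\infty\}$. Put $\Gamma=\bigcap_h\{\sigma_h<\infty\}$. Then (A3) and (A4) yield
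$$\mathcal E_{0,T}\big[e^{LT}w_{2h}(\sigma_h)1_{\sigma_h<\infty}\big]\ge\mathcal E_{0,T}\big[\varepsilon e^{-LT}1_\Gamma\big].$$

As $h\downarrow0$, the times $\sigma_h$ increase to some $\sigma$. On $\Gamma$, either $\sigma_h=\sigma$ eventually, or $M$ is continuous at $\sigma$ by quasi-left-continuity. In both cases $w_{2h}(\sigma_h)\to0$. So the left side tends to $0$, and $P(\Gamma)=0$. This proves the claim.

For $t\le u\le t+h$, Lemma 1(a) gives
$$\mathcal E_{t,u}[M_u-M_t]\le\mathcal E_{t,u}\mathcal E_{u,T}\big[e^{LT}|M_u-M_t|\big]\le\Psi^h_t.$$
A lower bound that tends uniformly to $0$ follows by symmetry.

**Step 2: bounded quasi-left-continuous $M$.** On each interval $[t_i,t_{i+1}]$ of $\pi_n$, define
$$N^i_t=\mathcal E_{t,t_{i+1}}[y+M_{t_{i+1}}-M_{t_i}],\qquad U^i_t=N^i_t-y-(M_t-M_{t_i}).$$
Then $U^i_{t_{i+1}}=0$. By (2) and Step 1, $u_n:=\max_i\sup_t|U^i_t|\to0$ boundedly a.s. The pair
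$$(M^n+B^n,Y^n):=\sum_i(t_i,t_{i+1}]\cdot(N^i,N^i)$$
is fair. Its jumps and $Y^n$ are bounded by a constant $c$ independent of $n$, and $Y^n\to y$ in measure. By Lemma 6, it remains to show that $\langle M^n-M\rangle_T\to0$ in probability.

On $(t_i,t_{i+1}]$, the process $I=M^n-M+B^n$ has the same increments as $U^i$. Let $\bar U=\sum_iU^i_-1_{(t_i,t_{i+1}]}$. Apply Itô's formula to $(U^i)^2$, sum over $i$, and use $U^i_{t_{i+1}}=0$. For any stopping time $\rho$ this gives
$$[I]_\rho\le u_n^2-2\int_0^\rho\bar U\,dI.$$
Take $\rho=\rho_n=T\wedge\inf\{t:\operatorname{Var}(B^n)_t\ge R\}$, where $\operatorname{Var}$ denotes total variation. The stopped process $(M^n-M)^{\rho_n}$ is a bounded martingale, and $E[I]_{\rho_n}\ge E\langle M^n-M\rangle_{\rho_n}$. Hence, for each $R$,
$$E\langle M^n-M\rangle_{\rho_n}\le Eu_n^2+2(R+c)Eu_n\to0.\tag{9}$$

Apply Lemma 5(b) to $\mathcal E$ and $\mathcal E^*$. For each $\varepsilon>0$ there is $K'$, independent of $n$ and $R$, such that with probability at least $1-\varepsilon$,
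$$\operatorname{Var}(B^n)_{\rho_n}\le K'\big(1+\langle M\rangle_T+\langle M^n-M\rangle_{\rho_n}\big).$$
With (9), this gives $\lim_{R\to\infty}\limsup_nP(\rho_n<T)=0$. Using (9) again, $\langle M^n-M\rangle_T\to0$ in probability.

**Step 3: one predictable jump.** Let $M=\zeta1_{[\rho,T]}$, where $\rho$ is a predictable time with values in $(0,T]\cup\{\infty\}$. Here $\zeta$ is bounded, vanishes on $\{\rho=\infty\}$, and satisfies $E[\zeta|\mathcal F_{\rho-}]=0$.

Put $N^i_t=\mathcal E_{t,t_{i+1}}[\zeta1_{\rho\le t_{i+1}}]$ on $[t_i,t_{i+1}]$. By (A2) and (2), $|N^i_t-\zeta|\le\kappa2^{-n}$ on $\{\rho\le t\}$. By right-continuity, $\zeta_n=\sum_iN^i_\rho1_{t_i<\rho\le t_{i+1}}$ is within $\kappa2^{-n}$ of $\zeta$.

Restrict the fair pair $\sum_i(t_i,t_{i+1}]\cdot(N^i,N^i)$ to the graph of $\rho$. The result is fair, and its second component vanishes a.e. Its martingale part is $(\zeta_n-E[\zeta_n|\mathcal F_{\rho-}])1_{[\rho,T]}$. By Lemma 6, $(0,M)$ is solvable.

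**Step 4: general $M$.** The set $J=\{\Delta\langle M\rangle\ne0\}$ is a countable disjoint union of graphs of predictable times $\rho_k$. The local martingale $1_{J^c}\cdot M$ has a continuous bracket, so it is quasi-left-continuous [JS, I.4.2]. By Step 2, stopping and Lemma 6, $(y,1_{J^c}\cdot M)$ is solvable. Patch in the jumps at $\rho_1,\dots,\rho_m$ using Step 3. Then let $m\to\infty$ and apply Lemma 6. ∎

**Proposition 8.** *For each $(Y,M)$ there is exactly one $G(Y,M)\in\mathcal V$ such that $(M-G(Y,M),Y)$ is fair. A pair $(M+B,Y)$ is super if and only if $dB\le-dG(Y,M)$. It is sub if and only if $dB\ge-dG(Y,M)$.*

*Proof.* Fix $M$. Given $Y$, take a fair drift $B^0$ from Proposition 7. Consider all $B$ with $dB\ge dB^0$ for which $(M+B,Y)$ is a super pair. This family is closed under maximal patches. By Lemma 5, its jumps are uniformly bounded and its terminal values are bounded in probability.

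Choose a sequence in the family with $dB^n\le dB^{n+1}$ and $B^n_T\uparrow\operatorname{ess\,sup}B_T$. By Lemma 3(c), its uniform limit $\overline B(Y)$ belongs to the family. The maximal patch of $\overline B(Y)$ with another super drift cannot have a larger terminal value. So every super drift satisfies $dB\le d\overline B(Y)$.

Since $d\overline B(Y)\ge dB^0$, the drift $\overline B(Y)$ is also sub, hence fair. By Lemma 3(b),
$$|d\overline B(Y)-d\overline B(Y')|\le L|Y-Y'|\,dt.\tag{10}$$
By symmetry there is a least sub drift $\underline B(Y)$, which is fair and satisfies (10). In view of Lemma 3(b), it remains to show that the increasing process $C(Y)=\overline B(Y)-\underline B(Y)$ vanishes.

By patching, the extremal drifts for $M$ and for a stopped process $M^\tau$ agree on $(0,\tau]$. For $Y=0$, those for $M^\tau$ are constant after $\tau$, by Lemma 3(d),(e). We may therefore assume that $M$, $\overline B(0)$ and $\underline B(0)$ are bounded.

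Fix $s<T$ and $y\in\mathbb R$. By (10), Picard iteration gives bounded solutions on $[s,T]$ of
$$d\overline X=dM+d\overline B(\overline X),\qquad d\underline X=dM+d\underline B(\underline X),\qquad\overline X_s=\underline X_s=y.$$
By Lemma 3(a), both are $\mathcal E$-martingales on $[s,T]$. Hence $\mathcal E_{0,T}\overline X_T=\mathcal E_{0,s}y=\mathcal E_{0,T}\underline X_T$. On the other hand,
$$d(\overline X-\underline X)\ge dC(\overline X)-L|\overline X-\underline X|\,dt.$$
By (5) and (A3), $C(\overline X)$ is constant on $[s,T]$. So (10) gives $dC(y)\le2L|\overline X-y|\,dt$ on $(s,T]$.

With $R=M+\overline B(0)$ we have $|\overline X_t-y|\le|R_t-R_s|+\kappa(t-s)$, where $\kappa$ does not depend on $s$. Restarting at each point of $\pi_n$ gives
$$C_T(y)\le2L\int_0^T|R_t-R_{[t]_n}|\,dt+\kappa2^{-n}\to0.$$
Finally, (10) gives $dC(Y)\le2L|Y-y|\,dt$ for every rational $y$. Thus $C(Y)=0$. ∎

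**Proof of Theorem B.** Restrictions of fair pairs to predictable sets are fair, which gives (G1). Property (G2) is (10), and (G4) is Lemma 5 applied to $\mathcal E$ and $\mathcal E^*$.

For (G3), every subsequence has a further subsequence to which Lemma 6 applies. By Proposition 8, both limiting drifts equal $-G(Y,M)$. So the densities $b^n$ converge $d\Lambda$-a.e., and dominated convergence applies.

The characterization of supermartingales and martingales follows from Lemma 3(a) and Propositions 4 and 8. It holds on any subinterval. Uniqueness of $(M,A)$ is (S2). Proposition 2 supplies the càdlàg version of $\mathcal E_{\cdot,t}\xi$. Any bounded solution is an $\mathcal E$-martingale with terminal value $\xi$, so it equals this version. ∎

## 6. The Brownian case

**Proof of Theorem A.** Here $\mathcal M$ consists of the integrals $Z\cdot W$ with $\int_0^T|Z_t|^2dt<\infty$ a.s. By (G1) and (G2), $G(0,0)=0$, and $G(Y,Z\cdot W)$ does not charge predictable $dt\otimes dP$-null sets. By (S3), therefore,
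$$dG(Y,Z\cdot W)=\gamma(Y,Z)\,dt$$
for a predictable process $\gamma(Y,Z)$.

For $q\in\mathbb Q^{1+d}$, set $g(t,q)=\gamma(q)_t$. By (G1), for every bounded predictable $\mathbb Q^{1+d}$-valued process $p$,
$$\gamma(p)_t=g(t,p_t)\quad\text{a.e.}\tag{11}$$

*Continuity.* This step is an instance of the principle that continuous local operators are superposition operators [Po]. We claim that for a.e. $(t,\omega)$, the function $g(t,\omega,\cdot)$ is uniformly continuous on bounded subsets of $\mathbb Q^{1+d}$.

Suppose not. Then there are $\delta>0$, a predictable set $D$ of positive measure, and uniformly bounded predictable rational-valued processes $p^n,q^n$, vanishing off $D$, such that on $D$
$$|p^n-q^n|\le1/n,\qquad|g(\cdot,p^n)-g(\cdot,q^n)|\ge\delta.$$
To obtain them, take the first suitable pair in a fixed enumeration.

A bounded sequence of random vectors has an a.e. convergent subsequence with measurable random indices [KS]. Applying this on the predictable $\sigma$-field, we may assume that $p^n\to p$ a.e. Then also $q^n\to p$. By (G3), $\gamma(p^n)$ and $\gamma(q^n)$ both tend to $\gamma(p)$ in measure. This contradicts (11).

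Set $g=0$ on the exceptional null set, and extend $g$ to $\mathbb R^{1+d}$ by continuity. Property 1 follows from (G2). Approximating $(Y,Z)$ by bounded rational-valued processes and using (G3), we get $\gamma(Y,Z)=g(\cdot,Y,Z)$ for all $Y\in\mathcal B$ and $Z\cdot W\in\mathcal M$. Property 3 is now Theorem B.

*Growth.* Given $\varepsilon$, take $K$ from (G4). Enumerate $\mathbb Q^d$, starting with $0$. Apply (G4) to the predictable $Z$ that maximizes $|g(t,0,z)|-K|z|^2$ over the first $j$ points, and let $j\to\infty$. This gives
$$P\Big(\int_0^T\sup_z\big(|g(t,0,z)|-K|z|^2\big)dt>\varepsilon\Big)\le\varepsilon.$$
The integral decreases in $K$, so property 2 follows.

*Uniqueness.* Let $g'$ also satisfy 1–3. Fix $(y,z)$, $\eta>0$ and $s\in\mathbb D$. Put $X=\mathcal E_{\cdot,s}y$ on $[0,s]$. Continue it by $dX=-g'(t,X,Z)\,dt+Z\,dW$, where $Z=z$ until the first time $\tau\ge s$ at which $|X-y|=\eta$, and $Z=0$ afterwards.

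This is a bounded solution for $g'$, hence also for $g$ by property 3. So $|g-g'|(t,y,z)\le2L\eta$ a.e. on $(s,\tau]$. For $s\le t\le\tau$,
$$|X_t-y|\le|z||W_t-W_s|+\int_s^t\big(|g'(r,y,z)|+L\eta\big)dr.$$
Hence these intervals cover $(0,T)$ as $s$ runs through $\mathbb D$. Let $\eta\to0$ and use continuity in $(y,z)$. ∎

**Corollary 9.** *In the Brownian case, suppose $\mathcal E$ is defined on $L^p$, $1\le p<\infty$, and satisfies the axioms there, with (A4) for sequences dominated in $L^p$. Then for every $\xi\in L^p$, the process $\mathcal E_{\cdot,T}\xi$ has a continuous version that solves the BSDE with the same driver $g$. It is a uniform limit in probability of bounded solutions with truncated terminal values.*

*Proof.* Let $\xi_n\downarrow\xi$ in $L^p$, and put $\Gamma_n=\{\sup_{t\in\mathbb D}(\mathcal E_{t,T}\xi_n-\mathcal E_{t,T}\xi)>\varepsilon\}$. Lemma 1(d) remains valid. Apply it at the first grid time where the difference exceeds $\varepsilon$, and refine the grid. We obtain
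$$\mathcal E_{0,T}\xi_n\ge\mathcal E_{0,T}[\xi+\varepsilon e^{-LT}1_{\Gamma_n}].$$
Thus $P(\bigcap_n\Gamma_n)=0$, and the convergence is uniform on $\mathbb D$. Increasing sequences are symmetric.

Apply this to $(\xi\vee-m)\wedge n$, first as $n\to\infty$ and then as $m\to\infty$. It follows that $\mathcal E_{\cdot,T}\xi$ has a continuous version $Y$ that is a uniform limit in probability of bounded $\mathcal E$-martingales $Y^k$. Let $Y^\tau$ be bounded, and stop $Y^k$ at $\tau\wedge\inf\{t:|Y^k_t-Y_t|\ge1\}$. Lemma 3(c) shows that $(0,\tau]\cdot(Y,Y)$ is fair. Apply Proposition 8. ∎

## 7. Stopping times and the Mertens decomposition

We return to a general filtration. Stopping times now take values in $[0,T]$.

For $\zeta\in L^\infty(\mathcal F_\tau)$, let $F=F^{\tau,\zeta}$ solve $dF=-dG(F,0)$ on $[\tau,T]$ with $F_\tau=\zeta$. By (G2) and $G(0,0)=0$, the solution exists and is bounded. Gronwall's lemma and (5) give, pathwise,
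$$|F_T^{\tau,\zeta}-F_T^{\tau',\zeta'}|\le e^{LT}|\zeta-\zeta'|+\kappa|\tau-\tau'|,\tag{12}$$
$$F_T^{\tau,\zeta}-F_T^{\tau,\zeta'}\ge e^{-LT}(\zeta-\zeta')\quad\text{on }\{\zeta\ge\zeta'\}.\tag{13}$$
Here $\kappa$ depends on the bounds of $\zeta$ and $\zeta'$.

Let $N^{\tau,\zeta}=\mathcal E_{\cdot,T}F_T$. For fixed $t$, the process $1_{\tau\le t}F$ is an $\mathcal E$-martingale on $[t,T]$. By (A2) and right-continuity, $N^{\tau,\zeta}=F$ on $[\tau,T]$. Define
$$\mathcal E_{\sigma,\tau}\zeta=N^{\tau,\zeta}_\sigma,\qquad\sigma\le\tau.$$

A càdlàg $\mathcal E$-supermartingale $X$, continued after $\tau$ by $F^{\tau,X_\tau}$, remains a supermartingale by Theorem B and (G1). It therefore dominates $N^{\tau,X_\tau}$. This is optional sampling: $\mathcal E_{\sigma,\tau}X_\tau\le X_\sigma$. For martingales we get equality. So the extension satisfies (A1) and agrees with the original operators at deterministic times.

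By (12), (13), Lemma 1(a) and right-continuity, the extension also has these properties.

- It is monotone, strictly so for $\sigma=0$, and $e^{2LT}$-Lipschitz on $L^\infty$.
- It is local: on $\Gamma\in\mathcal F_\sigma$, the value $\mathcal E_{\sigma,\tau}\zeta$ depends only on the restriction of $(\tau,\zeta)$ to $\Gamma$.
- It is continuous: if $\sigma\le\tau_n\to\tau$ and $\zeta_n\to\zeta$ boundedly a.s., then $\mathcal E_{\sigma,\tau_n}\zeta_n\to\mathcal E_{\sigma,\tau}\zeta$ a.s.

For the last property, the case $\sigma=0$ follows from (12) and (A4). The proof of Lemma 1(b) then shows that $\mathcal E_{\sigma,T}$ is continuous, and (12) gives the general case.

**Proof of Theorem C.** Let $X$ be a supermartingale system with $|X(\tau)|\le c$. Let $X^+$ be the regularization of $(X(t))_{t\le T}$ from Proposition 2. Approximating $\tau$ from the right by dyadic stopping times and using continuity, we get
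$$\delta(\tau):=X(\tau)-X^+_\tau\in[0,2c].$$
Following Mertens [M], we add these gaps back. For a finite set $\Sigma$ of stopping times, let $C^\Sigma\in\mathcal C$ jump by $\delta(\tau)$ at each $\tau\in\Sigma$. Coinciding times are counted once.

*Claim 1: $(X^++C^\Sigma,X^+)$ is super.*

Fix $s<t$ and $x\in L^\infty_s$. Let $s=\sigma_0\le\dots\le\sigma_k=t$ be the increasing rearrangement of $s$, $t$ and the times $(\tau\vee s)\wedge t$, $\tau\in\Sigma$. Put $N^j=N^{\sigma_j,X(\sigma_j)}$. For dyadic $r$ we have $X(r)\ge N^j_r$ on $\{r\le\sigma_j\}$. Hence $X^+\ge N^j$ on $[0,\sigma_j)$.

Let $V$ solve (3) for $(X^++C^\Sigma,X^+)$. Let $V'$ solve (3) for the fair pair $\sum_j(\sigma_{j-1},\sigma_j]\cdot(N^j,N^j)$. On the event where $h:=\sigma_j-\sigma_{j-1}>0$,
$$V_{\sigma_j}\le X(\sigma_j)+\varphi_h\big(V_{\sigma_{j-1}}-X^+_{\sigma_{j-1}}\big),\qquad V'_{\sigma_j}=X(\sigma_j)+\varphi_h\big(V'_{\sigma_{j-1}}-N^j_{\sigma_{j-1}}\big).$$
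Since $\varphi_h$ is increasing, induction gives $V_t\le V'_t$. Thus $\mathcal E_{s,t}V_t\le x$.

*Claim 2: the variables $C_T^\Sigma$ are bounded in probability.*

Write $X^+=X^+_0+M^0+B^0$ as in (S2), and let $\widehat C$ be the compensator of $C^\Sigma-C^\Sigma_0$. For $0<\lambda\le1$, the pair $(X^++\lambda C^\Sigma,X^+)$ is super by Lemma 3(b), with jumps at most $4c$. Its drift is $B^0+\lambda\widehat C$. The bracket of its martingale part is at most $2\langle M^0\rangle+4c\lambda^2\widehat C$.

By Lemma 5(b), there is $K$, independent of $\Sigma$ and $\lambda$, such that with probability at least $1-\varepsilon$,
$$B_T^0+\lambda\widehat C_T\le\varepsilon+LcT+K\big(2\langle M^0\rangle_T+4c\lambda^2\widehat C_T\big).$$
Take $\lambda=\min(1,1/(8cK))$. Then the $\widehat C_T$ are bounded in probability, and (S4) proves the claim.

Now choose increasing sets $\Sigma_n$ with $C_T^{\Sigma_n}\uparrow\operatorname{ess\,sup}_\Sigma C_T^\Sigma$, which is finite by Claim 2. Then $C^{\Sigma_n}$ converges uniformly to some $C\in\mathcal C$. Adding one more stopping time cannot increase the total, so $\Delta C_\tau=\delta(\tau)$ for every $\tau$. Thus the process $X:=X^++\Delta C$ satisfies $X_\tau=X(\tau)$.

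By Lemma 3(c), $(X^++C,X^+)$ is super. Since $X^++C=X+C_-$, Proposition 8 gives the decomposition. It is unique by (S2), because necessarily $\Delta C=X-X^+$.

Conversely, let $X$ have the stated form, and let $\sigma\le\tau$. Put $X'=X^+1_{[0,\tau)}+F^{\tau,X_\tau}1_{[\tau,T]}$. By Theorem B and (G1), $X'$ is a càdlàg $\mathcal E$-supermartingale. Therefore $X_\sigma\ge X'_\sigma\ge\mathcal E_{\sigma,\tau}X_\tau$. ∎

Theorem C also holds for submartingale systems, by symmetry. It holds on a stochastic interval $[\alpha,\beta]$ as well. To see this, extend the system by $N^{\alpha,X(\alpha)}$ before $\alpha$ and by $F^{\beta,X(\beta)}$ after $\beta$, and use (A1) and locality.

## 8. The reflected operator

**Proof of Theorem D.** For a given $\tau$, write $p(\theta)=\ell_\theta1_{\theta<\tau}+X(\tau)1_{\theta=\tau}$. Assume first that $X(\sigma)\le\mathscr Y_{\sigma,\tau}X(\tau)$ for all $\sigma\le\tau$.

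*Step 1: decomposition.* Write $\ell=\ell_0+M^\ell-G(\ell,M^\ell)+B^\ell$, where $B^\ell\in\mathcal V$ has bounded jumps. Let $R$ solve $dR=|dB^\ell|+LR\,dt$ with $R_0=0$, and put $\beta=T\wedge\inf\{t:R_t\ge k\}$.

By Lemma 3(a),(b), the process $\ell+R$ is an $\mathcal E$-submartingale on $[0,\beta]$. So is $N+R$, for every $\mathcal E$-martingale $N$. Let $\sigma\le\theta\le\tau\le\beta$. Since $X(\tau)\ge\ell_\tau$, optional sampling gives
$$\mathcal E_{\sigma,\tau}[X(\tau)+R_\tau]\ge\mathcal E_{\sigma,\theta}[p(\theta)+R_\theta]\ge\mathcal E_{\sigma,\theta}p(\theta)+R_\sigma.$$
Taking the essential supremum over $\theta$ shows that $X+R$ is an $\mathcal E$-submartingale system on $[0,\beta]$.

Apply Theorem C and let $k\to\infty$. We find that $X(\tau)=X_\tau$ for a process $X=X_0+M+B+C_-$, with $M$ a local martingale, $B\in\mathcal V$ and $C\in\mathcal C$. The jumps of $M+B$ equal $X-X_-$ and are bounded, so $M\in\mathcal M$. Let $A'-A$ be the Jordan decomposition of $B+G(X,M)$. Uniqueness follows as in Theorem C.

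*Step 2: the support of $A$.* Fix $q\in\mathbb D$ and a rational $\varepsilon>0$. Put
$$\beta=T\wedge\inf\{t\ge q:X_t\le\ell_t+\varepsilon\},$$
and let $q\le\sigma\le\theta_0\le\tau\le\beta$.

For $\sigma\le\theta\le\tau$ we have $\mathscr Y_{\theta,\tau}X_\tau\ge X_\theta>\ell_\theta+\varepsilon$ on $\{\theta<\tau\}$. An essential supremum is a countable supremum. By locality, we can therefore choose stopping times $\theta_n\le\theta_{n+1}\le\tau$ such that
$$\mathcal E_{\theta_n,\theta_{n+1}}p(\theta_{n+1})\ge p(\theta_n)+\varepsilon1_{\theta_n<\tau}.$$
Let $\theta_n\uparrow\theta_\infty$. Since $\ell$ has left limits, $p(\theta_n)$ converges to some $p_\infty$. Apply $\mathcal E_{0,\theta_n}$ and pass to the limit:
$$\mathcal E_{0,\theta_\infty}p_\infty\ge\mathcal E_{0,\theta_\infty}\big[p_\infty+\varepsilon1_{\{\theta_n<\tau\text{ for all }n\}}\big].$$
By strict monotonicity, a.s. $\theta_n=\tau$ for large $n$. Hence
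$$\mathcal E_{\sigma,\theta_0}p(\theta_0)\le\lim_n\mathcal E_{\sigma,\theta_n}p(\theta_n)=\mathcal E_{\sigma,\tau}X_\tau.$$

Since $\theta_0$ was arbitrary, $X$ is an $\mathcal E$-submartingale system on $[q,\beta]$. By Theorem C, $dA=0$ on $(q,\beta]$. These countably many intervals cover $\{X_->\ell_-\}$, so $\int(X_--\ell_-)\,dA=0$.

*Step 3: the converse.* Let $X$ have the stated form. For $\sigma\le\tau$ and $\varepsilon>0$, put
$$\theta=\tau\wedge\inf\{t\ge\sigma:X_t\le\ell_t+\varepsilon\}.$$
On $(\sigma,\theta]$ we have $X_-\ge\ell_-+\varepsilon$, so $dA=0$ there. Since $X\le X^+$ and $\ell$ is right-continuous, $X_\theta\le p(\theta)+\varepsilon$. Theorem C on $[\sigma,\theta]$ gives
$$X_\sigma\le\mathcal E_{\sigma,\theta}X_\theta\le\mathscr Y_{\sigma,\tau}X_\tau+e^{2LT}\varepsilon.$$
Let $\varepsilon\to0$. ∎
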